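# ANALYTIC AND GEVREY HYPOELLIPTICITY OF SUMS OF SQUARES IN THE PLANE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The exact range of Gevrey classes in which hypoellipticity holds is determined for every sum of squares of real analytic vector fields in $\mathbb R^2$ satisfying the bracket condition. In particular, Christ's conjectured criterion for analytic hypoellipticity is proved for any number of vector fields, as is his conjecture on the associated nonlinear eigenvalue problems.

## CONTENTS

1. Introduction
2. Coordinates and a normal form
3. Preliminaries
4. Necessity: Eigenvalues obstruct regularity
5. Existence of nonlinear eigenvalues
6. Sufficiency: The case $q=\infty$
7. Sufficiency: The case $q<\infty$
8. Comments

## 1. INTRODUCTION

Let $X_j$ be finitely many real vector fields with analytic coefficients in an open subset of $\mathbb R^2$, whose iterated brackets span the tangent space everywhere. Let

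$$L=\sum_j X_j^2+\sum_j c_jX_j+c_0,$$

with real-valued analytic $c_j$. When does analytic or Gevrey regularity of $Lu$ force the same regularity of $u$? For the analytic class, Christ [8] conjectured an answer in 1996 and established it for generic pairs of vector fields. This paper answers the question for every such $L$ and every Gevrey class. It contains:

- A formula for the optimal Gevrey exponent of $L$ at any point.
- A proof of Conjecture 1.1 of [8], and of the extension to arbitrarily many vector fields proposed in Section 10 of [8].
- A proof of the eigenvalue conjecture, Conjecture 1.5 of [8], for a larger class of potentials.

Denote by $G^s$, $s\ge1$, the functions that locally satisfy $|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|!^s$. Thus $G^1=C^\omega$.

**Definition.** $L$ is $G^s$ hypoelliptic at $p$ if every distribution $u$ with $Lu\in G^s$ near $p$ belongs to $G^s$ near $p$. It is $G^s$ hypoelliptic in an open set if this holds at each point of the set.

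The type $m$ at $p$ is the least integer such that the brackets with at most $m$ factors span the tangent space at $p$. We always write $n=m-1$. Suppose that $m\ge2$ and, say, $X_1(p)\neq0$. As Section 2 shows, there are analytic coordinates $(x,t)$ centered at $p$ in which $X_1=\partial_x$ and

$$D:=\sum_{i<j}\det(X_i,X_j)^2=e(x,t)\Big(x^{2n}+\sum_{k=2}^{2n}d_k(t)x^{2n-k}\Big),\qquad e>0,\quad d_k(0)=0. \tag{1.1}$$

**Definition.** With $\operatorname{ord}$ denoting the order of vanishing at $0$, set

$$q=\min_k\frac{\operatorname{ord}d_k}{k}\in(0,\infty],\qquad \theta=\frac1{mq},\qquad s_0=\frac1{1-\theta}.$$

If $m=1$, set $q=\infty$.

For two vector fields, $q$ is the invariant introduced in [8]. We shall see that $\theta<1$. Our main result shows, incidentally, that $q$ does not depend on the choices made.

**Theorem 1.1.** *Let $s\ge1$. If $s\ge s_0$, then $L$ is $G^s$ hypoelliptic in a neighborhood of $p$. If $s<s_0$, then $L$ is not $G^s$ hypoelliptic at $p$.*

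**Theorem 1.2.** *The following are equivalent.*

(a) *$L$ is analytic hypoelliptic in a neighborhood of $p$.*

(b) *In some analytic coordinates centered at $p$, the $X_j$ generate the same module over the analytic functions as $\partial_x$ and $x^{m-1}\partial_t$.*

(c) *$q=\infty$.*

(d) *The type does not have a strict local maximum at $p$.*

The negative half of these theorems depends on an eigenvalue problem. For $n\geq1$ and real $a_k$, let

$$P(x,\zeta)=x^{2n}+\sum_{k=2}^{2n}a_k\zeta^kx^{2n-k},\qquad P(x,1)\ge0\ \text{ for all }x\in\mathbb R. \tag{1.2}$$

Let $E(P)$ be the set of $\zeta\in\mathbb C$ for which $-\partial_x^2+P(x,\zeta)$ annihilates a nonzero Schwartz function.

**Theorem 1.3.** *Unless $P\equiv x^{2n}$, the set $E(P)$ is infinite and has no finite accumulation point.*

Conjecture 1.5 of [8] is the assertion that this set is nonempty when $P$ is the square of a real polynomial.

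The implication (b) $\Rightarrow$ (a) is due to Grušin [11]. Christ [8] reduced the converse, for two vector fields, to the eigenvalue problem, and solved that problem outside a pluripolar set of polynomials. Eigenvalues for potentials of the form $(x^l-\zeta x^k)^2$ were obtained in [17], [8], [21], [10], [6].

The exponent $s_0$ also has precedents. Christ announced a link between $q$ and Gevrey regularity for two vector fields [9], and Bove and Tartakoff [5] proved Gevrey hypoellipticity for a class of planar models. For the fields $\partial_x,\ x^{m-1}\partial_t,\ x^{l-1}t^k\partial_t$, with $1\le l<m$, one has $1/s_0=1-(m-l)/km$. Optimality was proved by Métivier [15] for $m=2$ and $l=k=1$, by Chinni [7] for $m=2l$, and by Bove and Mughetti [3] for $l=1$. The general member of this family is listed as open in [7]. I have not seen the text of the recent preprint [4] on a sum of two squares in two variables, and there may be overlap for the operators treated there.

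Several ideas below are borrowed. The normalization (1.1), the rescaling and overall plan of Section 4, and the use of a Wronskian of finite order come from [8]. The category argument in Lemma 3.2 goes back to [16]. Lemma 4.1 is in the spirit of Wiman–Valiron theory [12]. Section 6 uses the parameter trick familiar from parabolic equations [2], and the deformation in Section 7 is a piecewise linear relative of Whitney's interpolation between roots [20].

The principal new steps are an arithmetic obstruction to the absence of eigenvalues (Section 5), a convexity argument that replaces parametrices (Lemma 4.2), and a uniform estimate of analyticity as one approaches $p$ (Lemma 7.2).

## 2. COORDINATES AND A NORMAL FORM

Suppose that $m\ge2$. Choose coordinates in which $X_1=\partial_x$, and write $X_j=\alpha_j\partial_x+\beta_j\partial_t$. Then

$$\sum\beta_j^2\le D\le C\sum\beta_j^2. \tag{2.1}$$

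By induction, the coefficient of $\partial_t$ in a bracket with $k$ factors lies in the ideal generated by the $\partial_x^i\beta_j$ with $i<k$. Moreover $\partial_x^{k-1}\beta_j$ is itself such a coefficient. So the type at $(x_0,t_0)$ is $1$ plus half the order of vanishing of $D(\cdot,t_0)$ at $x_0$. Weierstrass preparation, followed by a translation of $x$ by a function of $t$, now gives (1.1).

**Lemma 2.1.** *Conditions* (b), (c), (d) *are equivalent. They hold at every point of a punctured neighborhood of $p$.*

*Proof.* We may assume that $m\geq 2$. If $q=\infty$, then by (2.1) each $\beta_j$ is divisible by $x^n$, and some quotient is nonzero at $0$. This gives (b). Under (b) the type equals $m$ along $x=0$, which gives (d). A nearby point $(x_0,t_0)$ has type $m$ only if the polynomial in (1.1) equals $(x-x_0)^{2n}$ at $t_0$. This forces $x_0=0$ and $d_k(t_0)=0$ for all $k$. Hence (d) implies (c).

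For small $t\neq0$, the distinct roots of that polynomial are locally analytic in $t$, have constant multiplicities, and do not meet. A real root therefore stays real, and the type is constant along its graph. All remaining points near $p$, other than $p$, are elliptic. □

When $q<\infty$, give the monomial $x^it^k$ the weight $iq+k$.

**Lemma 2.2.** *Let $m\ge2$. After an analytic change of coordinates and division by a positive analytic function,*

$$L=\partial_x^2+V\partial_t^2+B\partial_t+b_1\partial_x+b_0,\qquad V=\sum\Theta_j^2. \tag{2.2}$$

*All these functions are real and analytic, $B$ lies in the ideal generated by the $\Theta_j$, and each $\Theta_j(x,0)$ vanishes to order exactly $n$.*

*If $q=\infty$, each $\Theta_j$ is divisible by $x^n$. If $q<\infty$, then $mq>1$, all monomials in the $\Theta_j$ have weight at least $nq$, and the part of $V$ of weight $2nq$ is*

$$V_0(x,t)=x^{2n}+\sum_{k=2}^{2n}a_kt^{kq}x^{2n-k}\ge0.$$

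*Here the $a_k$ are not all zero, and $a_k=0$ unless $kq$ is an integer.*

*Proof.* Suppose first that $q<\infty$. By (1.1) and (2.1), $\varepsilon^{-nq}\beta_j(\varepsilon^qx,\varepsilon t)$ stays bounded as $\varepsilon\to0$. So all monomials in $\beta_j$ have weight at least $nq$. The part of $D$ of weight $2nq$ is thus a sum of squares of polynomials of weight $nq$. It depends on $t$, so $nq\ge1$ and $mq>1$.

For any $q$, put $\alpha=\sum\alpha_j^2\geq 1$ and $Z=\sum\alpha_jX_j$. Let $t'$ solve $Zt'=0$ with $t'(0,t)=t$. If $q<\infty$, the equation

$$\partial_xt'=-\alpha^{-1}\Big(\sum\alpha_j\beta_j\Big)\partial_tt'$$

shows that all monomials in $t'-t$ have weight at least $mq>1$. Passing to the coordinates $(x,t')$ therefore preserves lowest weight parts. For any $q$, it multiplies $D$ by a positive function.

In the new coordinates $\sum\alpha_j\beta_j=0$, so $D=\alpha\sum\beta_j^2$ and $L$ has no mixed second derivative. The coefficient of $\partial_t$ in $L$ is

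$$\sum(\alpha_j\partial_x\beta_j+\beta_j\partial_t\beta_j+c_j\beta_j)=\sum(-\partial_x\alpha_j+\partial_t\beta_j+c_j)\beta_j.$$

Divide $L$ by $\alpha$ and take $\Theta_j=\alpha^{-1/2}\beta_j$, so that $V=D/\alpha^2$. A dilation of $t$ makes the coefficient of $x^{2n}$ in $V(x,0)$ equal to $1$. A constant rotation of the vector $(\Theta_j)$ makes every $\partial_x^n\Theta_j(0)$ nonzero. □

From now on $L$ has the form (2.2). If $q<\infty$, then for all small complex $(x,t)$,

$$|\Theta_j|\le C(|x|+|t|^q)^n,\qquad\text{and}\qquad |\Theta_j|\ge C^{-1}|x|^n\ \text{ when }|x|\ge C|t|^q. \tag{2.3}$$

## 3. PRELIMINARIES

Fix a small polydisc $\Delta\subset\mathbb C^2$ about $0$ in which all the functions above are holomorphic and bounded. Let $\Omega=(-\delta,\delta)\times(-\delta',\delta')$, with $\overline\Omega\subset\Delta$. Let $\mathcal H$ be the completion of $C_0^\infty(\Omega)$ in the norm

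$$\|u\|_{\mathcal H}^2=\int_\Omega|u_x|^2+V|u_t|^2.$$

Norms without subscripts are $L^2$ norms. Since $\|u\|\le2\delta\|u_x\|$, we may regard $\mathcal H$ as a subspace of $L^2(\Omega)$. The bilinear form of $-L$ is

$$\mathcal B(u,\varphi)=\int_\Omega u_x\varphi_x+Vu_t\varphi_t-\big((B-V_t)u_t+b_1u_x+b_0u\big)\varphi. \tag{3.1}$$

Because $B-V_t$ lies in the ideal of the $\Theta_j$, this form is bounded on $\mathcal H$. For small $\delta$ it satisfies $\operatorname{Re}\mathcal B(u,\bar u)\ge\frac12\|u\|_{\mathcal H}^2$. The Lax–Milgram lemma gives a bounded solution operator $L^{-1}:L^2(\Omega)\to\mathcal H$.

By Hörmander's theorem [13], $L$ is $C^\infty$ hypoelliptic. By the closed graph theorem, $L^{-1}$ is then continuous from $C^\infty(\overline\Omega)$ to $C^\infty(\Omega)$. We take $\delta'\leq\delta$ so small that $V>0$ on the sides $x=\pm\delta$. For $f\in C^\infty(\overline\Omega)$, elliptic regularity shows that $L^{-1}f$ is smooth up to these open sides and vanishes on them.

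We use the following classical fact [18, Chapter 2].

**(S)** Let $Q$ be a monic polynomial of degree $2n$. In the sector $|\arg y|<\pi/2m$, the equation $\phi''=Q\phi$ has a nonzero solution which, together with its derivative, is $O(e^{-c|y|^m})$ along each ray. Every independent solution exceeds $e^{c|y|^m}$ in modulus far out on each such ray. Here $c>0$ depends on the ray. The same holds in the opposite sector.

Until the end of Section 4, assume that $q<\infty$. Let $E$ be the set of $z\in\mathbb C$ for which $\phi''=V_0(y,z)\phi$ has a nonzero Schwartz solution on $\mathbb R$. Fix $\beta$ with $\max(1,m(1-\theta))<\beta<m$, and put

$$\omega(y)=\langle y\rangle^\beta,\qquad \langle y\rangle=(1+y^2)^{1/2}.$$

**Lemma 3.1.** (i) *$E$ has no finite accumulation point, and it contains a point with negative imaginary part.*

(ii) *Suppose that $\operatorname{Re}\sigma>0$ and that $\phi''=\sigma^2V_0(y,z)\phi$ has a nonzero solution that is $O(e^{\omega})$ on $\mathbb R$. Then $z\sigma^\theta\in E$.*

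*Proof.* Define $P$ by (1.2), using the coefficients of $V_0$. Then $V_0(y,z)=P(y,e^{q\log z})$ for every determination of the logarithm. By Theorem 1.3, which is proved independently in Section 5, $E$ is nonempty and locally finite. It is invariant under conjugation. It contains no real point, since for real $z$ a Schwartz solution satisfies $\int|\phi'|^2+V_0|\phi|^2=0$.

For (ii), the entire function $\phi(\sigma^{-1/m}y)$ solves the equation with potential $V_0(y,z\sigma^\theta)$. It is $O(\exp(C|y|^\beta))$ on the line $\sigma^{1/m}\mathbb R$, which lies in the two sectors of (S). Hence it decays in both sectors. □

For large $\tau>0$ set

$$x=\tau^{-1/m}y,\qquad t=\tau^{-\theta}z,\qquad h=\tau^{\theta-1}.$$

Then $\tau^{-2/m}L$ becomes

$$L_h=\partial_y^2+V_h\,(h\partial_z)^2+B_h\,h\partial_z+b_{1,h}\partial_y+b_{0,h},$$

where $V_h=\tau^{2n/m}V$, $B_h=\tau^{(n-1)/m}B$, $b_{1,h}=\tau^{-1/m}b_1$ and $b_{0,h}=\tau^{-2/m}b_0$. By Lemma 2.2, as $h\to0$ with $z\in\mathbb C$ bounded and $y=o(\tau^{1/m})$,

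$$V_h=V_0(y,z)+o(\langle y\rangle^{2n}),\qquad B_h=o(\langle y\rangle^n),\qquad b_{i,h}=o(1). \tag{3.2}$$

**Lemma 3.2.** *Suppose that $L$ is $G^s$ hypoelliptic at $0$ for some $1\le s<s_0$, and let $\xi\in\mathbb R$. Then there are $\delta_1>0$ and $C,K\geq1$ with the following property. Put $I_h=\{y\in\mathbb R:|y|\le\delta_1\tau^{1/m}\}$. For all small $h$ there is a smooth function $u_h$ on $I_h\times\mathbb C$, entire in $z$, such that*

$$|u_h(y,z)|\le h^{-C}e^{K|\operatorname{Im}z|/h}, \tag{3.3}$$

*and, uniformly for $y\in I_h$ and $z$ in any compact set,*

$$L_hu_h=e^{iz/h}\big(e^{i\xi y}+o(1)\big). \tag{3.4}$$

*Proof.* Consider the Banach space of functions $f$ with

$$\|f\|_s=\sup_\alpha|\alpha|!^{-s}\|\partial^\alpha f\|_{L^\infty(\mathbb R^2)}<\infty.$$

By hypothesis it is the union, over large integers $l$, of the closed convex symmetric sets

$$\big\{f:\ |\partial^\alpha L^{-1}f|\le l^{|\alpha|+1}|\alpha|!^s\text{ on }[-1/l,1/l]^2\text{ for all }\alpha\big\}.$$

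Baire's theorem gives $\delta_1$ and $C$ such that

$$|\partial^\alpha L^{-1}f|\le C^{|\alpha|+1}|\alpha|!^s\|f\|_s\quad\text{on }[-\delta_1,\delta_1]^2. \tag{3.5}$$

Take $f=\exp(i\xi\tau^{1/m}x+i\tau t)$ and $N=\lceil\tau^{1/s}\rceil$. For large $\tau$ we have $\|f\|_s\le e^{sN}$. Choose an Ehrenpreis cutoff $\chi_N\in C_0^\infty(-\delta_1,\delta_1)$, equal to $1$ for $|t|\le\delta_1/2$, with $|\chi_N^{(j)}|\le(CN)^j$ for $j\le N$.

Put $g=\chi_N(t)L^{-1}f$. By (3.5) and Leibniz's rule, $|\partial_x^i\partial_t^Ng|\le(C\tau)^N$ for $i\le2$ and $|x|\le\delta_1$. By continuity of $L^{-1}$ on $C^\infty$, also $|\partial_x^ig|\le\tau^C$. The Fourier transform of $g$ in $t$ therefore satisfies

$$|\partial_x^i\hat g(x,\eta)|\le\min\big(\tau^C,(C_1\tau/|\eta|)^N\big),\qquad i\le2,$$

for some $C_1\geq1$. Let $K=e^2C_1$ and

$$\tilde g(x,t)=\frac1{2\pi}\int_{|\eta|\le K\tau}e^{it\eta}\hat g(x,\eta)\,d\eta.$$

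For large $\tau$ we have $\|g-\tilde g\|_{C^2}\le e^{-N}$. The derivatives of $\tilde g$ of order at most two are bounded by $\tau^Ce^{K\tau|\operatorname{Im}t|}$.

For small fixed $\varepsilon$, the function $L\tilde g-f$ is holomorphic in the disc $|t|\le\varepsilon N/\tau$. It is $O(\tau^Ce^{K\varepsilon N})$ there, and $O(e^{-N})$ on the real diameter. Apply the two constants theorem in each half disc. If $\varepsilon$ is small enough, it gives $|L\tilde g-f|\le e^{-cN}$ for $|t|\le\varepsilon N/2\tau$, that is, for $|z|\le\varepsilon Nh/2$.

Since $s<s_0$, we have $Nh\to\infty$. So $u_h=\tau^{2/m}\tilde g$ satisfies (3.3) and (3.4). □

## 4. NECESSITY: EIGENVALUES OBSTRUCT REGULARITY

This section proves the negative half of Theorem 1.1. Choose $z_0\in E$ with $\operatorname{Im}z_0<0$, a corresponding Schwartz solution $\phi_0\neq0$, and $\xi\in\mathbb R$ such that

$$\int\phi_0(y)e^{i\xi y}\,dy\ne0. \tag{4.1}$$

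Suppose that $L$ is $G^s$ hypoelliptic at $0$ for some $s<s_0$. With $u_h$ as in Lemma 3.2, define

$$S_h(z)=\max_{y\in I_h}|u_h(y,z)|e^{-\omega(y)},\qquad R_h(z)=S_h(z)\,|e^{-iz/h}|.$$

We shall show that $R_h$ stays bounded near $z_0$, and that this contradicts (4.1).

**Lemma 4.1.** *Suppose that, along a sequence $h\to0$, we have $z_h\to z_*$ and $R_h(z_h)\to\infty$. Suppose also that for some $\sigma\ne0$ with $|\arg\sigma|<\pi/4$,*

$$S_h(z_h+hw)\le(1+o(1))\,S_h(z_h)\,|e^{i\sigma w}| \tag{4.2}$$

*locally uniformly in $w\in\mathbb C$. Then $z_*\sigma^\theta\in E$.*

*Proof.* Let $y_h$ realize the maximum defining $S_h(z_h)$. Since $R_h(z_h)\ge1$, (3.3) gives $\omega(y_h)\le C/h$. As $\beta>m(1-\theta)$, it follows that $y_h=o(\tau^{1/m})$. So $y_h$ is interior to $I_h$, and (3.2) applies.

Put $g_h(y,w)=u_h(y,z_h+hw)/u_h(y_h,z_h)$. Locally uniformly in $w$,

$$|g_h|\le(1+o(1))e^{\omega(y)-\omega(y_h)}|e^{i\sigma w}|, \tag{4.3}$$

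$$(\partial_y^2+V_h\partial_w^2+B_h\partial_w+b_{1,h}\partial_y+b_{0,h})g_h=o(1). \tag{4.4}$$

By the theorems of Montel and Liouville, $g_h(y_h,w)\to e^{i\sigma w}$. Hence at the point $(y_h,0)$,

$$\partial_y^2g_h+b_{1,h}\partial_yg_h=\sigma^2V_0(y_h,z_h)+o(\langle y_h\rangle^{2n}).$$

The function $\log|g_h(y,0)|-\omega(y)$ has a maximum at $y_h$, where $g_h=1$. So at that point $\partial_yg_h=\omega'+i\kappa$ for some real $\kappa$, and $\operatorname{Re}\partial_y^2g_h\le\omega''+\omega'^2-\kappa^2$. Consequently

$$\operatorname{Re}\big(\sigma^2V_0(y_h,z_h)\big)\le C\langle y_h\rangle^{2\beta-2}+o(\langle y_h\rangle^{2n}).$$

Since $\operatorname{Re}\sigma^2>0$ and $2\beta-2<2n$, the sequence $y_h$ is bounded.

Now $g_h$ and its $w$ derivatives are locally bounded on $\mathbb R\times\mathbb C$, by (4.3). So are $\partial_yg_h$ and $\partial_y^2g_h$, by (4.4) and interpolation. A subsequence therefore converges locally uniformly. By (4.3) and Liouville's theorem the limit is $\phi(y)e^{i\sigma w}$, where $\phi\not\equiv0$ and $|\phi|\le e^\omega$. By (4.4), $\phi''=\sigma^2V_0(y,z_*)\phi$, and Lemma 3.1(ii) applies. □

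**Lemma 4.2.** *On each compact subset of $\{\operatorname{Im}z<0\}$ we have $h\log R_h\le o(1)$ uniformly.*

*Proof.* Fix $0<\gamma\le1/2$. For $c\ge0$ let

$$M_h(c)=\max_{\operatorname{Im}z=-c}\big(h\log S_h(z)-\gamma\log|z-i|\big).$$

By (3.3) the maximum is attained, and $M_h(c)\le Kc+o(1)$. The three lines theorem, applied for each $y$ to $u_h(y,z)(z-i)^{-\gamma/h}$, shows that $M_h$ is convex.

Every sequence $h\to0$ thus has a subsequence along which $\max(M_h(c),c)$ converges locally uniformly on $(0,\infty)$. The limit $M$ is convex, and $c\le M(c)\le Kc$. We claim that $M(c)=c$ for $c>2\gamma$. This gives $h\log R_h(z)\le\gamma\log|z-i|+o(1)$ locally uniformly for $\operatorname{Im}z<-2\gamma$. Since $\gamma$ is arbitrarily small, the lemma will follow.

Suppose instead that $M(c_1)>c_1$ for some $c_1>2\gamma$. Since $M(0+)=0$, convexity gives $M(c)>c$ for all $c\ge c_1$. For all but countably many such $c$, the derivative $\mu=M'(c)$ exists and exceeds $1$.

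Fix such a $c$, and let $z_h$ realize $M_h(c)$. By (3.3) the $z_h$ are bounded, so a subsequence tends to some $z=z(c)$ with $\operatorname{Im}z=-c$. Since $M(c)>c$, we have $R_h(z_h)\to\infty$.

Because the $M_h$ are convex and their limit is differentiable at $c$, we have $h^{-1}(M_h(c+hb)-M_h(c))\to\mu b$ uniformly for bounded real $b$. Therefore

$$\log\frac{S_h(z_h+hw)}{S_h(z_h)}\le-\mu\operatorname{Im}w+\gamma\operatorname{Re}\frac{w}{z-i}+o(1).$$

This is (4.2) with $\sigma=\mu-i\gamma/(z-i)$, and $|\sigma-\mu|\le\gamma$ ensures that $|\arg\sigma|<\pi/4$. Lemma 4.1 gives

$$F(z,\mu):=z\Big(\mu-\frac{i\gamma}{z-i}\Big)^{\theta}\in E.$$

The set $E$ is countable, so uncountably many of the pairs $(z(c),M'(c))$ lie on one level set of $F$. One of these pairs, $(z,\mu)$, is then a limit of others, $(z_k,\mu_k)$, with $c_k\ne c$. Since $M'$ is nondecreasing,

$$\operatorname{Im}\frac{\mu_k-\mu}{z_k-z}=\frac{(\mu_k-\mu)(c_k-c)}{|z_k-z|^2}\ge0.$$

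By the implicit function theorem, these difference quotients tend to

$$-\frac{F_z}{F_\mu}=-\frac{\sigma}{\theta z}-\frac{i\gamma}{(z-i)^2}.$$

As $|z-i|\ge|z|$ and $\theta<1$, the imaginary part of this number is at most $(2\gamma-\mu c)/(\theta|z|^2)$. That is negative, a contradiction. □

**Lemma 4.3.** *As $h\to0$, $R_h$ stays bounded on each compact subset of $\{\operatorname{Im}z<0\}\setminus E$.*

*Proof.* Otherwise $R_h(z_h')\to\infty$ along some sequence $z_h'\to z_*\notin E$ with $\operatorname{Im}z_*<0$. Let $z_h$ maximize $R_h(z)e^{-|z-z_h'|^2/h}$ over a fixed closed disc about $z_*$ in the lower half plane. Then

$$R_h(z_h)\ge R_h(z_h')e^{|z_h-z_h'|^2/h}.$$

So $R_h(z_h)\to\infty$, and $z_h-z_h'\to0$ by Lemma 4.2. Maximality now gives $R_h(z_h+hw)\le(1+o(1))R_h(z_h)$ locally uniformly in $w$. This is (4.2) with $\sigma=1$. Hence $z_*\in E$, a contradiction. □

To finish the argument, take a small circle about $z_0$ in the lower half plane that avoids $E$. By Lemma 4.3, $v_h=e^{-iz/h}u_h$ satisfies $|v_h|\le Ce^{\omega(y)}$ on this circle. By Cauchy's formula, $v_h$ and its first two $z$ derivatives satisfy such a bound at $z_0$. Equations (3.2) and (3.4) then give, at $z=z_0$ and locally uniformly in $y$,

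$$\partial_y^2v_h+b_{1,h}\partial_yv_h-V_0(y,z_0)v_h=e^{i\xi y}+o(1).$$

As in Lemma 4.1, a subsequence converges. Its limit $v$ satisfies $|v|\le Ce^\omega$ and $v''-V_0(y,z_0)v=e^{i\xi y}$.

Pair this equation with $\phi_0(y)\chi(y/R)$, where $\chi\in C_0^\infty$ equals $1$ near $0$, and let $R\to\infty$. By (S), $\phi_0$ and $\phi_0'$ are $O(e^{-c|y|^m})$, so we obtain $\int\phi_0e^{i\xi y}\,dy=0$. This contradicts (4.1). □

## 5. EXISTENCE OF NONLINEAR EIGENVALUES

We prove Theorem 1.3. The eigenvalues are the zeros of a Wronskian $W$, and we shall compare $W(0)$ with the constant factor in its asymptotics at $+\infty$.

Choose $R\ge1$ such that $|x^{-2n}P(x,\zeta)-1|\le1/2$ whenever $|x|>R|\zeta|/2$. For real $x>R|\zeta|$, expand $\sqrt P=\sum_{k\ge0}\gamma_k\zeta^kx^{n-k}$, where $\gamma_0=1$. A primitive is

$$\Phi(x,\zeta)=\sum_{k\ne m}\frac{\gamma_k\zeta^kx^{m-k}}{m-k}+\gamma_m\zeta^m\log x.$$

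The function $\psi=P^{-1/4}e^{-\Phi}g$ solves $\psi''=P\psi$ provided that

$$g(x)=1-\frac12\int_x^\infty\big(1-e^{2\Phi(x)-2\Phi(x')}\big)\big[P^{-1/4}(P^{-1/4})''g\big](x')\,dx'.$$

For $x\ge x_0=R(1+|\zeta|)$, the function $\operatorname{Re}\Phi$ increases, and $P^{-1/4}(P^{-1/4})''=O(x^{-m-1})$ uniformly in $\zeta$. Iteration therefore converges, and gives $g=1+O(x^{-m})$ and $g'=O(x^{-1})$.

The resulting solution $\psi(x,\zeta)$ extends to all $x$ and is entire in $\zeta$. The bounds at $x_0$, together with Gronwall's inequality on $[0,x_0]$, give

$$|\psi(0,\zeta)|+|\psi'(0,\zeta)|\le\exp\big(C(1+|\zeta|)^{2m}\big).$$

Put $\psi_\pm(x)=\psi(\pm x,\pm\zeta)$. Both functions solve $\psi''=P(x,\zeta)\psi$. Their Wronskian is

$$W(\zeta)=\psi_+\psi_-'-\psi_+'\psi_-=-\psi(0,\zeta)\psi'(0,-\zeta)-\psi'(0,\zeta)\psi(0,-\zeta).$$

It is an even entire function of finite order, and by (S) its zero set is $E(P)$.

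At $\zeta=0$ we have $\psi=(2x/\pi m)^{1/2}K_\nu(x^m/m)$, where $K_\nu$ is the modified Bessel function of order $\nu=1/2m$. As $r\to0$,

$$2K_\nu(r)=\Gamma(\nu)(r/2)^{-\nu}+\Gamma(-\nu)(r/2)^\nu+O(r^{2-\nu}).$$

Hence

$$W(0)=-\frac{\Gamma(\nu)\Gamma(-\nu)}{\pi m}=\frac2{\sin(\pi/2m)}. \tag{5.1}$$

In particular $W\not\equiv0$, so $E(P)$ has no finite accumulation point.

Let $Q\ge0$ be any nonconstant polynomial of degree at most $2n$. Let $\psi_\pm$ be nonzero real solutions of $\psi''=Q\psi$ that decay at $\pm\infty$, respectively. Since $(\psi\psi')'=\psi'^2+Q\psi^2$, the functions $w_\pm=\mp\psi_\pm'/\psi_\pm$ are positive on $\mathbb R$. They satisfy

$$\mp w_\pm'+w_\pm^2=Q. \tag{5.2}$$

They are the only nonnegative solutions of (5.2) on $\mathbb R$. Indeed, any such solution produces a solution $\exp(\mp\int w_\pm)$ of the linear equation that is bounded at $\pm\infty$.

Put $H_Q=(w_++w_-)/2$. Let $d(x)$ be the distance from $x$ to the complex zeros of $Q$.

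**Lemma 5.1.** *We have $w_\pm(x)\le1+\max_{|x'-x|\le1}\sqrt{Q(x')}$. Moreover, there is $C=C(n)$ such that*

$$\big|H_Q-\sqrt Q\big|\le\frac{C}{d^2\sqrt Q}\qquad\text{wherever }d\sqrt Q\ge C.$$

*Proof.* If $Q\le\Lambda^2$ on $[x-1,x]$, then $\Lambda+1/(x'-x+1)$ is a supersolution of the equation for $w_-$ there, and is infinite at the left endpoint. This proves the first bound for $w_-$. Reflection gives it for $w_+$.

For the second bound, substitute $x'=x+d(x)y/4$. The potential becomes $\mu^2\rho(y)^2$, where $\mu=d(x)\sqrt{Q(x)}/4$ and $\rho(0)=1$. Factoring $Q$ shows that $\rho$, $1/\rho$, $\rho'$ and $\rho''$ are bounded on $[-2,2]$ in terms of $n$ alone.

The function $w_0=\mu\rho-\rho'/2\rho$ satisfies $w_0'+w_0^2=\mu^2\rho^2+O(1)$. In the new variable, $v=w_--w_0$ therefore satisfies

$$v'+(w_-+w_0)v=O(1).$$

Here $w_-+w_0\ge c\mu$ for large $\mu$, and $v(-1)=O(\mu)$ by the first bound. Hence $v(0)=O(1/\mu)$.

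Likewise $w_+(0)=\mu+\rho'(0)/2+O(1/\mu)$. The terms $\rho'(0)/2$ cancel in the mean, and undoing the substitution gives the result. □

We may therefore define

$$J(Q)=\int_{\mathbb R}\big(H_Q-\sqrt Q\big)\,dx.$$

This quantity is unchanged when $Q(x)$ is replaced by $r^2Q(rx+b)$, for $r>0$ and real $b$.

**Lemma 5.2.** *For $\zeta\ge0$ we have $\log(W(\zeta)/2)=J(P(\cdot,\zeta))+I(\zeta)$. Here*

$$I(\zeta)=\int_{-X}^X\sqrt{P(x,\zeta)}\,dx-\Phi(X,\zeta)-\Phi(X,-\zeta)$$

*is independent of large $X$. Moreover $I(0)=0$, and $I(\zeta)=I(1)\zeta^m+b\zeta^m\log\zeta$ for a constant $b$.*

*Proof.* Write $H=H_{P(\cdot,\zeta)}$. Then $W=2H\psi_+\psi_-$ at every point, so

$$2\int_{-X}^XH=\log\frac{\psi_+(-X)\psi_-(X)}{\psi_+(X)\psi_-(-X)}=2\log\frac W2-\log(H\psi_+^2)(X)-\log(H\psi_-^2)(-X).$$

By Lemma 5.1 and the construction of $\psi$, we have $\log(H\psi_\pm^2)(\pm X)=-2\Phi(X,\pm\zeta)+o(1)$. Letting $X\to\infty$ proves the first assertion. The formula for $I$ follows from the homogeneity of $P$ and the identity

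$$\Phi(\zeta X,\pm\zeta)=\zeta^m\Phi(X,\pm1)+\gamma_m(\pm\zeta)^m\log\zeta.\qquad\square$$

Take $\zeta=0$ and use (5.1), with any integer $k\ge2$ in place of $m$. This gives

$$J(ax^{2k-2})=-\log\sin(\pi/2k)\qquad\text{for all }a>0. \tag{5.3}$$

**Lemma 5.3.** *Let $x_1,\dots,x_l$ be the distinct real zeros of $P(\cdot,1)$, where $l\geq0$, and let $2m_j-2$ be their multiplicities. Then*

$$\lim_{\zeta\to+\infty}J(P(\cdot,\zeta))=-\sum_{j=1}^l\log\sin(\pi/2m_j).$$

*Proof.* By scale invariance, $J(P(\cdot,\zeta))=J(\lambda^2P(\cdot,1))$ with $\lambda=\zeta^m$. Fix a small $\varepsilon>0$. By Lemma 5.1, the complement of the intervals $|x-x_j|\le\varepsilon$ contributes $O(1/\lambda)$ to this integral.

On the $j$th interval put $x=x_j+\lambda^{-1/m_j}y$. The rescaled potentials $Q_\lambda(y)$ converge locally uniformly to $ay^{2m_j-2}$, for some $a>0$. The corresponding $w_\pm$ are locally bounded by Lemma 5.1, and equicontinuous by (5.2). By uniqueness of nonnegative solutions, they converge to the functions $w_\pm$ of the limiting potential.

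For $C\le|y|\le\varepsilon\lambda^{1/m_j}$, Lemma 5.1 gives $|H_{Q_\lambda}-\sqrt{Q_\lambda}|\le C|y|^{-m_j-1}$. By dominated convergence, the contribution of the $j$th interval tends to $J(ay^{2m_j-2})$. Now apply (5.3). □

**Lemma 5.4.** *Let $m,m_1,\dots,m_l\ge2$ be integers, with $l\ge0$, such that*

$$\sin(\pi/2m)=\prod_{j=1}^l\sin(\pi/2m_j). \tag{5.4}$$

*Then either $l=1$ and $m_1=m$, or $l=2$, $m_1=m_2=2$ and $m=3$.*

*Proof.* For $\alpha$ in a number field $F$, put $\mathcal N(\alpha)=|N_{F/\mathbb Q}(\alpha)|^{1/[F:\mathbb Q]}$. This is multiplicative and does not depend on $F$.

The number $2\sin(\pi/2k)$ is a root of unity times $1-e^{i\pi/k}$. The norm of the latter is the value at $1$ of the $2k$th cyclotomic polynomial. If $k$ is a power of $2$, this value is $2$ and the degree is $k$. Otherwise the value is $1$. Thus

$$\mathcal N(\sin(\pi/2k))=\begin{cases}2^{-1+1/k}&\text{if $k$ is a power of }2,\\2^{-1}&\text{otherwise.}\end{cases}$$

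For $k\ge2$ this lies in $[2^{-1},2^{-1/2}]$, and it equals $2^{-1/2}$ only for $k=2$.

Apply $\mathcal N$ to (5.4). We find that $l\le2$, and that $l=2$ forces $m_1=m_2=2$, whence $m=3$. The case $l=0$ is impossible, and $l=1$ gives $m_1=m$. □

*Proof of Theorem 1.3.* Suppose that $W$ has only finitely many zeros. By Hadamard's theorem, $W=\Pi e^g$ for polynomials $\Pi$ and $g$, with $\Pi$ monic. By Lemmas 5.2 and 5.3, as $\zeta\to+\infty$,

$$\operatorname{Re}g(\zeta)+\deg\Pi\cdot\log\zeta=I(1)\zeta^m+b\zeta^m\log\zeta+\log2-\sum_j\log\sin(\pi/2m_j)+o(1).$$

Since $\operatorname{Re}g$ is a polynomial on $\mathbb R$, this forces $b=0$, $\Pi=1$, and

$$|W(\zeta)|=\frac{2e^{I(1)\zeta^m}}{\prod_j\sin(\pi/2m_j)}\qquad\text{for all real }\zeta. \tag{5.5}$$

Setting $\zeta=0$ and using (5.1), we obtain (5.4).

In the first case of Lemma 5.4, $P(x,1)=(x-x_1)^{2n}$. Since $P$ has no term in $x^{2n-1}$, we get $P\equiv x^{2n}$.

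In the second case, $m=3$ and $P(x,1)=(x^2-a^2)^2$ with $a>0$. Then $\Phi(X,\pm1)=X^3/3-a^2X$, so

$$I(1)=2\int_{-a}^a(a^2-x^2)\,dx>0.$$

Thus (5.5) contradicts the evenness of $W$. □

## 6. SUFFICIENCY: THE CASE $q=\infty$

Suppose that $Lu\in G^s$ near $0$. To prove that $u\in G^s$ near $0$, it suffices to show that on some neighborhood of $0$,

$$\|\partial_t^ku\|\le C^{k+1}k!^s\qquad\text{for all }k. \tag{6.1}$$

Indeed, by [14, Theorem 8.6.1], the $G^s$ wave front set of $u$ lies in the characteristic variety of $L$, and so consists of multiples of $dt$. On the other hand, (6.1) gives $|\widehat{\chi_Nu}(\xi,\tau)|\le C(CN^s/|\tau|)^N$ for Ehrenpreis cutoffs $\chi_N$. This excludes every covector with $\tau\ne0$.

Consider Lipschitz maps $\Psi_a(x,t)=(Y_a(x,t),T_a(t))$ from $\Omega$ into $\Delta$, defined for complex $|a|<a_0$. We assume that $\Psi_a$, and its first derivatives at almost every point, are holomorphic in $a$. We also assume that $\Psi_0$ is the identity, and that $\Psi_a$ is a bi-Lipschitz homeomorphism of $\Omega$ for real $a$.

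**Lemma 6.1.** *Suppose that, almost everywhere and for all $|a|<a_0$,*

$$|\partial_xY_a-1|\le\tfrac12,\quad|T_a'-1|\le\tfrac12,\quad\sqrt V\,|\partial_tY_a|\le C_0,\quad|\Theta_j\circ\Psi_a|\le C_0\sqrt V. \tag{6.2}$$

*Then there is a holomorphic family of operators $\mathcal R_a:L^2(\Omega)\to\mathcal H$, $|a|<a_1$, of norm at most $C$, such that*

$$(L^{-1}f)\circ\Psi_a=\mathcal R_a(f\circ\Psi_a)\qquad\text{for real }a.$$

*The constants $a_1\in(0,1)$ and $C$ depend only on $a_0$, $C_0$, $L$ and $\Omega$.*

*Proof.* Define a form $\mathcal B_a$ from (3.1) by composing the coefficients with $\Psi_a$, multiplying the measure by $T_a'\,\partial_xY_a$, and making the substitutions

$$\partial_x\mapsto\frac1{\partial_xY_a}\partial_x,\qquad\partial_t\mapsto\frac1{T_a'}\Big(\partial_t-\frac{\partial_tY_a}{\partial_xY_a}\partial_x\Big).$$

Each $t$ derivative in (3.1) is accompanied by a factor $\Theta_j$. So by (6.2), $\mathcal B_a$ is a bounded holomorphic family of operators from $\mathcal H$ to its dual. Schwarz's lemma gives $\|\mathcal B_a-\mathcal B\|\le C|a|$. Hence $\mathcal B_a$ is invertible for small $|a|$, and we set

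$$\mathcal R_af=-\mathcal B_a^{-1}(fT_a'\,\partial_xY_a).$$

Schwarz's lemma also gives $|\Theta_j\circ\Psi_a-\Theta_j|\le C|a|\sqrt V$. For small real $a$, therefore, $V\circ\Psi_a$ is comparable to $V$. Composition with $\Psi_a$ preserves the compactly supported Lipschitz functions, which are dense in $\mathcal H$, and so by (6.2) it is an isomorphism of $\mathcal H$. A change of variables gives $\mathcal B_a(u\circ\Psi_a,\varphi\circ\Psi_a)=\mathcal B(u,\varphi)$, which proves the identity. □

**Proposition 6.2.** *If $q=\infty$, then $L$ is $G^s$ hypoelliptic at $p$ for every $s\ge1$.*

*Proof.* The case $m=1$ is elliptic. Otherwise, let $Lu\in G^s$ near $\overline\Omega$. Then $u$ is smooth, and is $G^s$ where $x\ne0$. After multiplying $u$ by a smooth cutoff in $x$ and another in $t$, we may assume that $u\in C_0^\infty(\Omega)$, and that $f=Lu$ satisfies $|\partial_t^jf|\le C^{j+1}j!^s$ for $|t|\le\delta'/2$.

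Take $\Psi_a=(x,t+a\chi(t))$, where $\chi\in C_0^\infty(-\delta'/2,\delta'/2)$ equals $1$ near $0$. Each $\Theta_j$ is $x^n$ times a nonvanishing function, so (6.2) holds for small $a$. Differentiate $u\circ\Psi_a=\mathcal R_a(f\circ\Psi_a)$ at $a=0$. This gives

$$\|\chi^k\partial_t^ku\|\le\sum_j\binom kjC^{k-j+1}(k-j)!\,C^{j+1}j!^s\le C^{k+1}k!^s,$$

which is (6.1). □

## 7. SUFFICIENCY: THE CASE $q<\infty$

By Lemma 2.1 and Proposition 6.2, we may assume that $L$ is hypoelliptic in every $G^s$, including the analytic class, on $\Omega\setminus\{0\}$. We first estimate

$$u=L^{-1}f,\qquad f=\phi(x)e^{i\nu t},\qquad\nu\in\mathbb R,\quad\phi\in C^\infty[-\delta,\delta],\quad|\phi|\le1. \tag{7.1}$$

All constants will be independent of $\nu$ and $\phi$. We need the Cauchy–Kovalevskaya theorem in the following form.

**Lemma 7.1.** *Given $R,l>0$, there are $\eta,C>0$ with the following property. Let $I$ be an open interval of length at most $l$, and consider*

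$$v_{xx}+A_1v_{tt}+A_2v_t+A_3v_x+A_4v=g$$

*on $I\times\{t\in\mathbb C:|t|<R\}$, with Cauchy data at a point $x_*\in I$. Suppose that all given functions are smooth, and holomorphic in $t$. Suppose also that $|A_i|\le\eta$, and that $g$ and the Cauchy data are bounded by $1$. Then there is a smooth solution on $I\times\{|t|<R/2\}$, holomorphic in $t$, with $|v|+|v_x|\le C$.*

*Proof.* Solve for $v_{xx}$ by a Neumann series. Its $j$th term is a sum of $4^j$ expressions, each involving $d$ differentiations in $t$ and $i$ integrations in $x$, with $d\le i\le2j$. By Cauchy's inequality, each is at most $C\eta^j(Cd)^dl^i/i!\le C(C\eta)^j$. So the series converges for small $\eta$, and the equation gives smoothness. □

The next lemma says that the radius of analyticity of $u$ in $t$ is at least comparable to $|t|$.

**Lemma 7.2.** *There are $\delta_2,C>0$ such that, whenever $0<16\rho\le|t_0|\le\delta_2$, the function (7.1) satisfies*

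$$\|\partial_t^ju(\cdot,t_0)\|_{L^2(-\delta,\delta)}\le C^{j+1}j!\,\rho^{-j-C}e^{8|\nu|\rho}\qquad\text{for all }j\ge0.$$

*Proof.* By symmetry, assume that $t_0>0$. Let $\mathcal M$ denote any bound of the form $C\rho^{-C}e^{8|\nu|\rho}$.

*Step 1: the roots.* By the theorems of Weierstrass and Puiseux, for small $t>0$ each $\Theta_j$ is a nonvanishing analytic function times $n$ factors $x-r(t)-i\tilde r(t)$. Here $r$ and $\tilde r$ are convergent Puiseux series with real coefficients, and they are $O(t^q)$ by (2.3). List the distinct series $r$ that occur as $r_1(t)<\dots<r_l(t)$.

Any convergent Puiseux series $g$ satisfies

$$|g(t')|+t|g'(t')|\le C|g(t)|\qquad\text{for small }t>0\text{ and complex }|t'-t|\le t/2. \tag{7.2}$$

We apply this to the $r_i$, to their differences, and to the $\tilde r$.

Put $w=K\rho t_0^{q-1}$, with $K$ fixed so that $|r_i(t)-r_i(t_0)|<w$ for $|t-t_0|\le\rho$. Then $\rho^C\le w\le Kt_0^q$. For $k=1,\dots,4$ let

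$$U_k=\{x\in\mathbb R:\min_i|x-r_i(t_0)|<kw\}.$$

These sets lie in $\{|x|\le Ct_0^q\}$, and their components have length $O(w)$.

*Step 2: removing the right side near the roots.* On $U_4\times\{|t-t_0|<8\rho\}$, with $t$ complex, (2.3) gives $|\Theta_j|\le Ct_0^{nq}$. Write $w^2L$ in the variables $x/w$ and $(t-t_0)/\rho$. Since $(w/\rho)t_0^{nq}=Kt_0^{mq-1}$ and $mq>1$, all its coefficients, other than that of the second $x$ derivative, tend to $0$ with $t_0$.

Lemma 7.1 therefore gives a solution of $Lv=f$ on $U_4\times\{|t-t_0|<4\rho\}$, holomorphic in $t$, with $|v|+|v_x|\le\mathcal M$.

Choose $\chi_1\in C_0^\infty(U_4)$ equal to $1$ on $U_3$. Choose $\chi_2$ supported in $|t-t_0|<3\rho$ and equal to $1$ for $|t-t_0|\le2\rho$. Their $k$th derivatives may be taken to be $O(w^{-k})$ and $O(\rho^{-k})$, respectively. Put

$$\tilde u=u-\chi_1(x)\chi_2(t)v,\qquad\tilde f=L\tilde u.$$

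Then $\tilde u=L^{-1}\tilde f$ and $|\tilde f|\le\mathcal M$. For $|t-t_0|<2\rho$ we have $\tilde f=(1-\chi_1)f-[L,\chi_1]v$. This extends holomorphically in $t$ to that disc, is bounded there by $\mathcal M$, and vanishes for $x\in U_3$.

*Step 3: a deformation that follows the roots.* Let

$$T_a(t)=t+a\rho\,\chi_3((t-t_0)/\rho),$$

where $\chi_3\in C_0^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. For $|t-t_0|\le\rho$, put $e_i(t)=r_i(T_a(t))-r_i(t)$. Let $e(\cdot,t)$ be the function that equals $e_i(t)$ at $r_i(t)$, is affine between consecutive $r_i(t)$, and is constant on the two remaining half lines. For other $t$ put $e=0$. By (7.2), for small complex $a$,

$$|e_i|\le C|a|w,\qquad|e_{i+1}-e_i|\le C|a|(r_{i+1}-r_i),\qquad|e_i'|+|r_i'|\le Ct_0^{q-1}.$$

Hence $|e|\le C|a|w$ and $|\partial_xe|\le C|a|$. At $x=(1-\lambda)r_i+\lambda r_{i+1}$, with $0<\lambda<1$,

$$\partial_te=(1-\lambda)e_i'+\lambda e_{i+1}'-\big((1-\lambda)r_i'+\lambda r_{i+1}'\big)\partial_xe.$$

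So $|\partial_te|\le Ct_0^{q-1}$ almost everywhere.

Set $Y_a=x+\chi_4(x)e(x,t)$, where $\chi_4\in C_0^\infty(U_2)$ equals $1$ on $U_1$ and $|\chi_4'|\le C/w$. Then

$$|\partial_xY_a-1|+|T_a'-1|\le C|a|,\qquad\sqrt V\,|\partial_tY_a|\le Ct_0^{mq-1}\le C.$$

Since $Y_a(r_i(t),t)=r_i(T_a(t))$, every linear factor of $\Theta_j$ satisfies

$$|Y_a-r(T_a)-i\tilde r(T_a)|\le2|x-r(t)|+C|\tilde r(t)|\le C|x-r(t)-i\tilde r(t)|.$$

Hence $|\Theta_j\circ\Psi_a|\le C|\Theta_j|$. For small real $a$, the maps $T_a$ and $Y_a(\cdot,t)$ are increasing and fix the ends of their intervals. Thus Lemma 6.1 applies, with constants independent of $t_0$ and $\rho$.

For real $a$, the map $Y_a(\cdot,t)$ preserves $U_2$ and fixes its complement pointwise. Therefore $\tilde f\circ\Psi_a=\tilde f(x,T_a(t))$, which extends holomorphically in $a$. It follows that $\tilde u\circ\Psi_a$ extends to a holomorphic $\mathcal H$-valued function of $|a|<a_1$, of norm at most $\mathcal M$.

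On the set $\{x\notin U_2,\ |t-t_0|<\rho/2\}$ we have $\tilde u\circ\Psi_a=\tilde u(x,t+a\rho)$. Cauchy's inequality bounds the $L^2$ norms of $\partial_t^j\tilde u$ and $\partial_t^j\partial_x\tilde u$ over this set by $\mathcal Mj!(a_1\rho)^{-j}$. Sobolev's inequality in $t$ then gives

$$\|\partial_t^j\partial_x^i\tilde u(\cdot,t_0)\|_{L^2((-\delta,\delta)\setminus U_2)}\le\mathcal M\,j!\Big(\frac2{a_1\rho}\Big)^j,\qquad i=0,1. \tag{7.3}$$

*Step 4: returning to the roots.* Each component $I$ of $U_3$ contains an interval of length $w$ disjoint from $U_2$. Averaging over that interval and using (7.3), we find $x_*\in I$ such that

$$\sum_{i=0}^1\sum_{j\ge0}\frac{(a_1\rho/4)^j}{j!}\,|\partial_t^j\partial_x^i\tilde u(x_*,t_0)|\le\mathcal M.$$

The Taylor series of $\tilde u(x_*,\cdot)$ and $\tilde u_x(x_*,\cdot)$ at $t_0$ thus define holomorphic Cauchy data for $|t-t_0|<a_1\rho/4$, bounded by $\mathcal M$. If $\delta_2$ is small enough, Lemma 7.1, scaled as in Step 2, gives a solution of $L\tilde v=0$ with these data on $I\times\{|t-t_0|<a_1\rho/8\}$. It satisfies $|\tilde v|\le\mathcal M$.

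On the real part of this set, $\tilde u$ and $\tilde v$ are both annihilated by $L$, and so are analytic. By the equation they have the same Taylor series at $(x_*,t_0)$. Hence they coincide. Cauchy's inequality now bounds $\partial_t^j\tilde u(\cdot,t_0)$ on $U_3$. Together with (7.3) and Cauchy's inequality for $v$, this proves the lemma. □

It remains to treat a thin strip about $t=0$. This is where $s_0$ enters.

**Lemma 7.3.** *There is $C$ such that the function (7.1) satisfies*

$$\|\partial_t^ku\|_{L^2(\Omega\cap\{|t|\le\delta_2\})}\le C^k\big(|\nu|+k^{s_0}\big)^{k+C}\qquad\text{for all }k\ge1.$$

*Proof.* Let $A\ge16$ be a large constant, to be chosen at the end. Until then, all other constants are independent of $A$. Put

$$\Lambda=|\nu|+(Ak)^{s_0},\qquad r=\Lambda^{-\theta},\qquad\ell=r^q=\Lambda^{-1/m},$$

$$M(x)=\Lambda(|x|+\ell)^n\ge1,\qquad u_j=\Lambda^{-j}\partial_t^ju.$$

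The definition of $s_0$ gives

$$\frac k{\Lambda r}=k\Lambda^{-1/s_0}\le\frac1A. \tag{7.4}$$

So Lemma 7.2 applies with $\rho=k/\Lambda$, and yields

$$\|u_j(\cdot,t)\|\le C^k\Lambda^C\qquad\text{for }j\le k\text{ and }r\le|t|\le\delta_2. \tag{7.5}$$

Let $\chi(t)$ be a cutoff supported in $|t|<2r$, equal to $1$ for $|t|\le r$, with $|\chi'|\le C/r$. Define

$$\mathcal E_j^2=\int\chi^2\big(|\partial_xu_j|^2+V|\partial_tu_j|^2\big),\qquad F_j=\|\chi Mu_j\|,\qquad\mathcal E=\max_{j\le k}(\mathcal E_j+F_j).$$

These quantities are finite, and $u_j$ vanishes at $x=\pm\delta$.

For $|t|\le2r$ and $|x|\ge K\ell$, with $K$ a large constant, (2.3) gives $M\le C\Lambda\sqrt V$. Hence $M|u_j|\le C\sqrt V|\partial_tu_{j-1}|$ there, for $j\geq1$. For $|x|\le2K\ell$, the weight $M$ is comparable to $1/\ell$, and every smooth $g$ satisfies

$$\ell^{-2}\int_{|x|\le K\ell}|g|^2\le C\int_{|x|\le2K\ell}|g'|^2+C\ell^{-2}\int_{K\ell\le|x|\le2K\ell}|g|^2.$$

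Therefore

$$F_j\le C(\mathcal E_j+\mathcal E_{j-1})\quad(j\ge1),\qquad F_0\le C\Lambda. \tag{7.6}$$

Next, Leibniz's rule gives

$$Lu_j=\Lambda^{-j}\partial_t^jf-\sum_{l=1}^j\binom jl\Lambda^{-l}\big(\partial_t^lV\,\partial_t^2+\partial_t^lB\,\partial_t+\partial_t^lb_1\,\partial_x+\partial_t^lb_0\big)u_{j-l}.$$

For complex $|t|\le3r$ we have $|\Theta_i|\le CM/\Lambda$. Apply Cauchy's inequality on discs of radius $r$, and use (7.4). In the term containing $\partial_tV$, use also $|\partial_tV|\le C\sqrt V\,M/(\Lambda r)$. For $|t|\le2r$ and $j\le k$ this gives

$$
\begin{aligned}
|Lu_j|\le1&+CA^{-1}M\sqrt V|\partial_tu_j|+C\sum_{l=2}^jA^{-l}M^2|u_{j-l+2}|\\
&+C\sum_{l=1}^jA^{-l}\big(M|u_{j-l+1}|+|\partial_xu_{j-l}|+|u_{j-l}|\big).
\end{aligned}
$$

No index on the right exceeds $j$. Hence $\|\chi M^{-1}Lu_j\|\le C(1+\mathcal E/A)$.

Multiply $Lu_j$ by $\chi^2\bar u_j$ and integrate by parts. The lower order terms are absorbed as in Section 3, because $\|\chi u_j\|\le2\delta\mathcal E_j$. Using (7.5) on the support of $\chi'$, we obtain

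$$\mathcal E_j^2\le C\|\chi'u_j\|^2+C\|\chi M^{-1}Lu_j\|\,F_j\le C^k\Lambda^C+C(1+\mathcal E/A)\mathcal E.$$

By (7.6), a bound of the same form holds for $\mathcal E^2$. Choosing $A$ large gives $\mathcal E\le C^k\Lambda^C$. This bounds the norm of $u_k$ over $|t|\le r$, and (7.5) covers the rest. □

*Proof of Theorem 1.1.* Necessity was proved in Section 4. By Lemma 2.1 and Proposition 6.2, it remains to prove hypoellipticity at $0$ when $q<\infty$ and $s\ge s_0>1$.

Let $Lu\in G^s$ near $\overline\Omega$. Then $u$ is smooth, and is $G^s$ away from $0$. Multiplying by a $G^s$ cutoff equal to $1$ near $0$, we may assume that $u\in C_0^\infty(\Omega)$, with $Lu$ still in $G^s$. Expand $Lu$ in a Fourier series on $|t|<\pi$:

$$Lu=\sum_{\nu\in\mathbb Z}f_\nu(x)e^{i\nu t},\qquad\sup|f_\nu|\le Ce^{-c|\nu|^{1/s}}.$$

Then $u=\sum_\nu L^{-1}(f_\nu e^{i\nu t})$. By Lemma 7.3,

$$\|\partial_t^ku\|_{L^2(|t|\le\delta_2)}\le C^{k+1}\sum_\nu e^{-c|\nu|^{1/s}}\big(|\nu|+k^{s_0}\big)^{k+C}\le C^{k+1}k!^s.$$

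This is (6.1). □

*Proof of Theorem 1.2.* We have $s_0=1$ exactly when $q=\infty$. So (a) and (c) are equivalent by Theorem 1.1, and Lemma 2.1 gives the rest. □

## 8. COMMENTS

1. Treves [19] conjectured that a sum of squares is analytic hypoelliptic exactly when every Poisson stratum of its characteristic variety is symplectic. This is false in dimensions four and higher [1]. Theorem 1.2 confirms it in the plane. Indeed, let $m\ge2$. If $q=\infty$, the characteristic variety is the symplectic manifold $\{x=\xi=0,\ \tau\neq0\}$, along which the type is constant. If $q<\infty$, the covectors annihilating all brackets with fewer than $m$ factors form the two rays $\{x=t=\xi=0,\ \tau\ne0\}$. These are strata of dimension one.

2. Section 10 of [8] discusses $\partial_x^2+(\Theta\partial_t)^2$ for four coefficients $\Theta$. Theorem 1.1 gives their optimal exponents:

   - $s_0=4/3$ for $\Theta=x(x^2+t^2)$ and for $\Theta=x(x^2-t^2)$;
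   - $s_0=6/5$ for $\Theta=x(x^2-t^3)$;
   - $s_0=3/2$ for $\Theta=x^2+t^2$.

3. When $q<\infty$, Theorem 1.1 and the Cauchy–Kovalevskaya theorem give a solution of $Lu=0$ that is not analytic at $p$. For $1<s<s_0$, the solutions outside $G^s$ obtained here have right sides in $G^s$. We have not shown that these right sides can be taken to vanish.

4. The positivity of $P$ is used throughout Section 5. The version of the eigenvalue conjecture with complex coefficients, mentioned in [8], is not addressed here.

## REFERENCES

[1] P. Albano, A. Bove and M. Mughetti, *Analytic hypoellipticity for sums of squares and the Treves conjecture*, arXiv:1605.03801.

[2] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

[3] A. Bove and M. Mughetti, *Optimal Gevrey regularity for certain sums of squares in two variables*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 25 (2024), 1877–1966.

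[4] A. Bove and M. Mughetti, *Gevrey regularity for a sum of two squares in two variables*, arXiv:2610.35427.

[5] A. Bove and D. S. Tartakoff, *Gevrey hypoellipticity for sums of squares with a non-homogeneous degeneracy*, Proc. Amer. Math. Soc. 142 (2014).

[6] S. Chanillo, B. Helffer and A. Laptev, *Non-linear eigenvalues and analytic hypoellipticity*, arXiv:math/0211308.

[7] G. Chinni, *On the sharp Gevrey regularity for a generalization of the Métivier operator*, arXiv:2201.09446.

[8] M. Christ, *Analytic hypoellipticity in dimension two*, arXiv:math/9602209.

[9] M. Christ, *On local and global analytic and Gevrey hypoellipticity*, Journées Équations aux dérivées partielles (1995), 1–7.

[10] O. Costin and R. D. Costin, *Failure of analytic hypoellipticity in a class of PDOs*, arXiv:math/0212167.

[11] V. V. Grušin, *A certain class of elliptic pseudodifferential operators that are degenerate on a submanifold*, Mat. Sb. 84 (1971).

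[12] W. K. Hayman, *The local growth of power series: a survey of the Wiman–Valiron method*, Canad. Math. Bull. 17 (1974).

[13] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).

[14] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[15] G. Métivier, *Non-hypoellipticité analytique pour $D_x^2+(x^2+y^2)D_y^2$*, C. R. Acad. Sci. Paris 292 (1981).

[16] O. A. Oleĭnik and E. V. Radkevič, *On the analyticity of solutions of linear partial differential equations*, Mat. Sb. 90 (1973).

[17] Pham The Lai and D. Robert, *Sur un problème aux valeurs propres non linéaire*, Israel J. Math. 36 (1980).

[18] Y. Sibuya, *Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient*, North-Holland, 1975.

[19] F. Treves, *Symplectic geometry and analytic hypo-ellipticity*, in Differential Equations: La Pietra 1996, Proc. Sympos. Pure Math. 65, 1999.

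[20] H. Whitney, *Local properties of analytic varieties*, in Differential and Combinatorial Topology, Princeton Univ. Press, 1965.

[21] C.-C. Yu, *Nonlinear eigenvalues and analytic-hypoellipticity*, Mem. Amer. Math. Soc. 134 (1998).
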